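\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,hyperref}

\def\R{{\mathbb R}}
\def\H{{\mathscr H}}
\def\V{{\mathscr V}}
\def\D{{\mathscr D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Stop}{Stop}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\Next}{Next}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal Transport and the Rectifiability\\ of Singular Doubling Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
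\maketitle

\noindent{\bf Abstract.}
Let $\mu$ be a pointwise doubling measure in $\R^n$ and let $2\le d<n$. We prove that $\mu$ is carried by countably many Lipschitz images of $\R^d$ if
\[
\int_0^1\beta(x,r)^2\,\frac{r}{\mu(B(x,r))^{1/d}}\,\frac{dr}{r}<\infty
\quad\text{for $\mu$-almost every }x,
\]
where $\beta$ is the $L^1$ Jones number. Neither absolute continuity nor a density bound is assumed. The same condition is necessary, for every Radon measure, once $\beta$ is replaced by a number that measures how far the support is from containing a segment. This characterizes rectifiability when the support is not close to being ruled. The exponent $1/d$ is sharp, and an example shows that the Marstrand--Mattila criterion and the known one-dimensional criteria do not extend to singular measures of dimension $d\ge2$. Both conditions come from estimates for the least total variation of a map that transports Lebesgue measure on the $d$-cube to a given measure.

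\medskip\noindent{\bf R\'esum\'e en Fran\c cais.}
Nous donnons une condition suffisante et une condition n\'ecessaire, avec le m\^eme poids optimal, pour qu'une mesure doublante, \'eventuellement singuli\`ere, soit port\'ee par des images lipschitziennes de $\R^d$. Les param\'etrages sont construits par transport optimal.

\medskip\noindent{\bf Key words/Mots cl\'es.}
Rectifiability, singular measures, doubling measures, Jones numbers, optimal transport.

\tableofcontents

\section{Introduction}
\subsection{Statement of Results}

We study multiscale conditions that decide whether a measure lives on Lipschitz images of $\R^d$, when the measure is allowed to be singular with respect to the Hausdorff measure $\H^d$. Throughout, $2\le d<n$ are integers, $\mu$ is a Radon measure on $\R^n$, and $\Sigma$ is its support.

\begin{definition}
The measure $\mu$ is \emph{$d$-rectifiable} if there are countably many Lipschitz maps $f_i:[0,1]^d\to\R^n$ whose images cover $\mu$-almost all of $\R^n$. It is \emph{purely $d$-unrectifiable} if every such image has measure zero.
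\end{definition}

This is Federer's definition; it does not require $\mu\ll\H^d$. For $x\in\Sigma$ and $r>0$ put
\[
\theta(x,r)=\frac{\mu(B(x,r))}{r^d},\qquad
\beta(x,r)=\inf_L\fint_{B(x,r)}\frac{\dist(y,L)}{r}\,d\mu(y),
\]
where $L$ runs over the affine $d$-planes.

The case of finite density is well understood. Azzam, David and Toro \cite{ADT} proved that a doubling measure is rectifiable and absolutely continuous where Tolsa's Wasserstein numbers $\alpha_d(x,r)$ from \cite{To} satisfy a Dini condition. The square Dini condition that they expected to suffice was established in \cite{ATT}. Criteria in terms of Jones numbers are given in \cite{AT} and \cite{ENV}. In all these results the lower density $\liminf_{r\to0}\theta(x,r)$ is finite, either by hypothesis or as a consequence.

Doubling measures can also be rectifiable while their density is infinite \cite{GKS,BS3}. For $d=1$ this is understood too. Badger and Schul \cite{BS1,BS2} showed that a pointwise doubling measure is $1$-rectifiable exactly when a dyadic $L^2$ version of $\int_0^1\beta^2\theta^{-1}dr/r$ is finite almost everywhere. Azzam and Mourgoglou \cite{AM} showed that a doubling measure with connected support is $1$-rectifiable exactly when its lower density is positive almost everywhere. Both proofs use the fact that a continuum of finite length is a Lipschitz curve, which has no analogue for surfaces. For $d\ge2$ the question is the identification problem discussed in \cite{Ba}. The sufficient conditions of \cite{BK,BS3} apply to singular measures, but they depend on covering numbers and make no use of flatness.

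Our first result is a square function criterion for $d\ge2$, with the weight $\theta^{-1/d}$. Set
\[
J_\beta(x)=\int_0^1\frac{\beta(x,r)^2}{\theta(x,r)^{1/d}}\,\frac{dr}{r}.
\]

\begin{theorem}\label{suff}
Let $\mu$ be a Radon measure on $\R^n$. The restriction of $\mu$ to
\[
\Big\{x\in\Sigma\,;\ \limsup_{r\to0}\frac{\mu(B(x,2r))}{\mu(B(x,r))}<\infty
\ \text{ and }\ J_\beta(x)<\infty\Big\}
\]
is $d$-rectifiable.
\end{theorem}

\begin{remark}
If $\mu$ is doubling, then $\beta(x,r)\le C\alpha_d(x,2r)$ by \cite[Lemma 2.5]{ADT}. Hence $\mu$ is $d$-rectifiable on the set where $\int_0^1\alpha_d^2\,\theta^{-1/d}\,dr/r<\infty$. The Wasserstein numbers need not be square integrable, or even tend to zero, provided the density grows.
\end{remark}

The same weight appears in a necessary condition. For a closed set $E$, $x\in E$ and $r>0$, let
\[
\lambda_E(x,r)=\inf_I\ \sup_{y\in I}\frac{\dist(y,E)}{r}\in[0,1],
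\]
where $I$ runs over the segments of length $r$ contained in $\overline B(x,2r)$.

\begin{theorem}\label{nec}
Let $\mu$ be a Radon measure on $\R^n$ and let $E\subset\Sigma$ be closed. The restriction of $\mu$ to
\[
\Big\{x\in E\,;\ \int_0^1\frac{\lambda_E(x,r)^2}{\theta(x,r)^{1/d}}\,\frac{dr}{r}=\infty\Big\}
\]
is purely $d$-unrectifiable.
\end{theorem}

Together, the two theorems solve the identification problem for supports that bend, or have holes, in every direction.

\begin{corollary}\label{char}
Suppose that for $\mu$-almost every $x$ there is a constant $C_x$ such that, for small $r$,
\[
\mu(B(x,2r))\le C_x\,\mu(B(x,r))\quad\text{and}\quad\beta(x,r)\le C_x\,\lambda_\Sigma(x,r).
\]
Then $\mu$ is $d$-rectifiable on $\{J_\beta<\infty\}$ and purely $d$-unrectifiable on $\{J_\beta=\infty\}$.
\end{corollary}

The next theorem shows that the exponent $1/d$ cannot be raised.

\begin{theorem}\label{ex}
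For each $d\ge2$ there is a purely $d$-unrectifiable doubling measure $\mu$ in $\R^{2d}$, whose support is homeomorphic to $[0,1]^d$, such that for $\mu$-almost every $x$:
\begin{enumerate}
\item every tangent measure of $\mu$ at $x$ is a multiple of $\H^d$ on a $d$-plane;
\item $\theta(x,r)\to\infty$ as $r\to0$;
\item $\int_0^1\beta(x,r)^2\,\theta(x,r)^{-q}\,dr/r<\infty$ for every $q>1/d$.
\end{enumerate}
\end{theorem}

Thus the upper density bound cannot be removed from the Marstrand--Mattila criterion (see \cite[Chapter 16]{Ma}). The theorem of \cite{AM} does not extend to doubling measures on $d$-dimensional manifolds, and the weight $\theta^{-1}$ of \cite{BS2} is not sufficient when $d\ge2$.

These results follow from a quantitative statement that needs no doubling. Let $U=(0,1)^d$. For a compactly supported probability measure $\nu$ on $\R^n$, define its \emph{least variation} by
\[
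\V(\nu)=\inf\big\{|Du|(U)\,;\ u\in BV(U;\R^n)\text{ pushes Lebesgue measure forward to }\nu\big\},
\]
with $\inf\emptyset=\infty$. Proposition \ref{BV} below says that $\nu$ is $d$-rectifiable if $\V(\nu)<\infty$, and that $\V(\nu)<\infty$ if $\nu$ lives on one Lipschitz image. So $\V$ takes the place of the length of the shortest curve in the traveling salesman theorem \cite{Jo,Ok}.

Let $\D$ be the family of half-open dyadic cubes $D\subset\R^n$ with side length $\ell(D)\le1$. For a closed set $F\subset\Sigma$ and a cube $D\in\D$ that meets $F$, put
\begin{align*}
\lambda_F(D)&=\sup\big\{\lambda_F(x,r)\,;\ x\in D\cap F,\ 2\sqrt n\,\ell(D)\le r\le4\sqrt n\,\ell(D)\big\},\\
\beta^*_F(D)&=\inf_L\ \sup\Big\{\fint_{B(y,s)}\frac{\dist(z,L)}{\ell(D)}\,d\mu(z)\,;\
y\in F\cap MD,\ \frac{\ell(D)}M\le s\le\ell(D)\Big\}.
\end{align*}
Both numbers are $0$ if $D$ misses $F$. Here $M=M(n)$ is a large constant, fixed in Section \ref{upper}, and $MD$ is the concentric dilate of $D$. The number $\beta^*_F$ is modeled on the anisotropic Jones numbers of \cite{BS2}.

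\begin{theorem}\label{main}
Let $\mu$ be a Radon measure, let $F\subset\Sigma\cap[0,1]^n$ be compact, and let $\nu$ be any probability measure on $F$. Then, with $C=C(n)$,
\begin{equation}\label{up}
\V(\nu)\le C+C\sum_{D\in\D}\beta_F^*(D)^2\,\ell(D)\,\nu(D)^{1-1/d}
\end{equation}
and
\begin{equation}\label{low}
\sum_{D\in\D}\lambda_F(D)^2\,\ell(D)\,\nu(D)^{1-1/d}\le C+C\,\V(\nu).
\end{equation}
\end{theorem}

\begin{corollary}\label{radon}
Every Radon measure $\mu$ is $d$-rectifiable on the set of points $x$ where
$\sum_{D\in\D,\,x\in D}\beta^*_\Sigma(D)^2\,\ell(D)\,\mu(D)^{-1/d}<\infty$.
\end{corollary}

\begin{remarks}
1. We do not obtain a pointwise characterization for all measures. For nearly ruled supports $\lambda_\Sigma$ can be much smaller than $\beta$, and one should not expect $J_\beta<\infty$ to be necessary. For instance, the product of a doubling measure with $\H^{d-1}$ on $\R^{d-1}$ is $d$-rectifiable whenever the first factor satisfies the condition of \cite{BS2}, whose weight is $\theta^{-1}$.

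2. Already for $d=1$, ordinary Jones numbers do not suffice in the absence of doubling \cite{MO}. This is why Corollary \ref{radon} uses $\beta^*$.
\end{remarks}

\subsection{Outline}

Section \ref{prelim} contains two lemmas on cutting convex sets and relates $\V$ to Lipschitz images. In Section \ref{upper} we prove \eqref{up}. We build a corona decomposition in the manner of David and Semmes \cite{DS}, and give each of its top cubes a convex subset of $U$ whose volume is exactly its mass. Optimal transport does this at a cost that is independent of the density, so no stopping time for the density is needed. A typical point may pass through infinitely many top cubes, and the main issue is to keep the constants from multiplying.

In Section \ref{lower} we prove \eqref{low} by applying the traveling salesman theorem to the images of lines. Section \ref{pointwise} gives the pointwise results, and Section \ref{examples} the examples.

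\section{Preliminary Results}\label{prelim}

\subsection{Notation}

Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n$. We write $|A|$ for Lebesgue measure, and $\Per(\Omega)$ for the surface area of the boundary of a bounded convex set $\Omega\subset\R^d$. If $L$ is an affine plane, $\pi_L$ is the orthogonal projection onto the parallel linear subspace. For functions of bounded variation we refer to \cite{AFP}.

By compactness in $BV$ and lower semicontinuity of the variation,
\begin{equation}\label{lsc}
\V(\nu)\le\liminf_j\V(\nu_j)
\end{equation}
whenever the $\nu_j$ are supported in a fixed ball and converge weakly to $\nu$. For the same reason, the infimum that defines $\V(\nu)$ is attained when it is finite.

\subsection{Two ways to cut a convex set}

In this subsection $\Omega\subset\R^d$ is bounded, open and convex, and $m_1,\dots,m_k$ are positive numbers with sum $|\Omega|$. Partitions are understood up to null sets.

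\begin{lemma}\label{slab}
There is a partition of $\Omega$ into open convex sets $\Omega_i$ with $|\Omega_i|=m_i$ and
\[
\sum_i\Per(\Omega_i)\le\Per(\Omega)+2dk\,|\Omega|^{1-1/d}.
\]
\end{lemma}

\begin{proof}
Cut $\Omega$ by hyperplanes orthogonal to a diameter. If a section has area $A$, the two cones over it with vertices at the ends of the diameter have total volume $A\diam(\Omega)/d$. Since $\diam\Omega\ge|\Omega|^{1/d}$, we get $A\le d\,|\Omega|^{1-1/d}$.
\end{proof}

The second partition is the semi-discrete case of Brenier's transport map \cite{Br,AHA}. The estimate expresses the fact that monotone maps have bounded variation \cite{AA}.

\begin{lemma}\label{cells}
Let $p_1,\dots,p_k\in\R^d$ be distinct. There is a partition of $\Omega$ into open convex sets $\Omega_i$ with $|\Omega_i|=m_i$ such that, if $S_{ij}$ is the area of $\Omega\cap\partial\Omega_i\cap\partial\Omega_j$, then
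\[
\sum_{i<j}|p_i-p_j|\,S_{ij}\le\diam\{p_1,\dots,p_k\}\,\Per(\Omega).
\]
\end{lemma}

\begin{proof}
For $h\in\R^k$ let
\[
\Omega_i=\{y\in\Omega\,;\ y\cdot p_i-h_i>y\cdot p_j-h_j\text{ for all }j\ne i\}.
\]
The function $h\mapsto\int_\Omega\max_i(y\cdot p_i-h_i)\,dy+\sum_im_ih_i$ has partial derivatives $m_i-|\Omega_i|$. It does not change when a constant is added to all the $h_i$, and it tends to infinity as $h\to\infty$ with $\min_ih_i=0$. So it has a minimum, and there $|\Omega_i|=m_i$ for all $i$.

On the face shared with $\Omega_j$, the outer normal $\mathbf n$ of $\Omega_i$ is $(p_j-p_i)/|p_j-p_i|$. Add the identities $\int_{\partial\Omega_i}(p_i-p_1)\cdot\mathbf n=0$. The interior faces contribute $-\sum_{i<j}|p_i-p_j|S_{ij}$, and $\partial\Omega$ contributes at most $\diam\{p_i\}\Per(\Omega)$.
\end{proof}

\subsection{The least variation and Lipschitz images}

\begin{proposition}\label{BV}
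Let $\nu$ be a compactly supported probability measure on $\R^n$.
\begin{enumerate}
\item For each $t>0$ there is a $t$-Lipschitz map $f:[0,1]^d\to\R^n$ with
$\nu(\R^n\setminus f([0,1]^d))\le C\,\V(\nu)/t$.
\item If $\nu$ is carried by $f([0,1]^d)$ and $f$ is Lipschitz, then $\V(\nu)\le C\Lip(f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first part, assume $\V(\nu)<\infty$ and let $u$ attain it. Subtract the mean of $u$ and extend the result to a function in $BV(\R^d;\R^n)$ with variation at most $C|Du|(U)$. The Lipschitz approximation theorem \cite[Theorem 5.34]{AFP} then gives a $t$-Lipschitz map $f$ with $|\{y\in U\,;\,u(y)\ne f(y)\}|\le C|Du|(U)/t$. This set contains $u^{-1}(\R^n\setminus f([0,1]^d))$.

For the second part, $\nu$ is a weak limit of measures $\sum_im_i\delta_{f(p_i)}$ with finitely many distinct $p_i\in[0,1]^d$. Apply Lemma \ref{cells} to $U$ and put $u=f(p_i)$ on $\Omega_i$. Then
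\[
|Du|(U)=\sum_{i<j}|f(p_i)-f(p_j)|\,S_{ij}\le C\Lip(f),
\]
and \eqref{lsc} applies.
\end{proof}

\subsection{A parameterization theorem}

We use the following special case of the bi-Lipschitz Reifenberg theorem of David and Toro; see \cite[Chapter 2 and Proposition 5.1]{DT}. The hypothesis below implies both their coherence conditions and their summability condition.

\begin{theorem}[\cite{DT}]\label{DTthm}
There are constants $\varepsilon_0>0$ and $C_0$, depending only on $n$, with the following property. Let $r_k=10^{-k}r_0$. For $k\ge0$ let $X_k\subset\R^n$ be an $r_k$-separated set, possibly empty. Suppose that $X_0$ is a single point and that each point of $X_{k+1}$ is at distance less than $2r_k$ from $X_k$. For $x\in X_k$ let $W_{x,k}$ be a $d$-plane through $x$.

For $y\in\R^n$ and $k\ge1$ let $\varepsilon_k(y)$ be the supremum of
\[
\|\pi_{W_{x,i}}-\pi_{W_{x',j}}\|+r_k^{-1}\dist(x',W_{x,i})
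\]
over $i,j\in\{k-1,k\}$, $x\in X_i\cap B(y,10^4r_k)$ and $x'\in X_j\cap B(y,10^4r_k)$; an empty supremum is $0$. Suppose that $\sum_k\varepsilon_k(y)^2\le\varepsilon^2\le\varepsilon_0^2$ for all $y$. Then there is a $C_0$-bi-Lipschitz embedding $g:\R^d\to\R^n$ such that
\[
\dist(z,g(\R^d))\le C_0\,\varepsilon\,r_k
\quad\text{for }x\in X_k\text{ and }z\in W_{x,k}\cap B(x,10r_k).
\]
\end{theorem}

\section{Proof of the upper bound - Theorem \ref{main}}\label{upper}

The proof has two parameters that depend only on $n$: a large integer $m$, and a small $\delta>0$ chosen after $m$. In this section, constants written $C$ are independent of $m$ and $\delta$, and those written $C_m$ may depend on $m$. We take $M=10^{m+6}$.

\subsection{Cubes and planes}

Let $\rho_k=2\sqrt n\,10^{-k}$ for $k\ge0$. By \cite[Theorem 2.1]{KRS} and its construction, there are nested finite Borel partitions $\Delta_k$ of $F$, with $\Delta_0=\{F\}$, whose elements $Q\in\Delta_k$ have $\rho_k$-separated centers $x_Q\in Q$ such that
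\[
F\cap B(x_Q,\rho_k/3)\subset Q\subset B(x_Q,6\rho_k/5).
\]
We call these sets cubes. Cubes of different generations are regarded as different, and $Q\subset P$ means that $Q$ is $P$ or a descendant of $P$. Put $\Delta=\bigcup_k\Delta_k$ and $\rho(Q)=\rho_k$ for $Q\in\Delta_k$. Disjoint cubes satisfy
\begin{equation}\label{sep}
|x_Q-x_{Q'}|\ge\tfrac13\max(\rho(Q),\rho(Q')).
\end{equation}
The \emph{weight} of a cube is
\[
w(Q)=\rho(Q)\,\nu(Q)^{1-1/d}.
\]
By H\"older's inequality, any family of disjoint cubes $Q\subset P$ satisfies
\begin{equation}\label{holder}
\sum w(Q)\le\Big(\sum\frac{\rho(Q)^d}{\rho(P)^d}\Big)^{1/d}w(P).
\end{equation}

Let $z_Q$ be the barycenter of $\mu$ on $B(x_Q,\rho(Q)/100)$. For $Q\in\Delta_k$ set
\[
b(Q)=\inf_L\ \max\Big\{\frac{\dist(z_R,L)}{\rho_k}\,;\
R\in\Delta_j,\ k-1\le j\le k+m,\ |x_R-x_Q|\le10^5\rho_k\Big\}.
\]

Suppose $\rho_k\le1$, and let $D\in\D$ meet $Q$, with $\rho_k/2<\ell(D)\le\rho_k$. All the balls used to define these points $z_R$ occur in the definition of $\beta_F^*(D)$. Since $\dist(\cdot,L)$ is convex, $b(Q)\le\beta_F^*(D)$. Moreover $w(Q)\le2\sum_D\ell(D)\nu(D)^{1-1/d}$, where the sum is over these $D$, and each $D$ arises from at most $C$ cubes $Q$. There are at most $C$ cubes with $\rho(Q)>1$, and they have $b(Q)^2w(Q)\le C$. Hence
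\begin{equation}\label{B}
\mathcal B:=\sum_{Q\in\Delta}b(Q)^2w(Q)\le C+C\sum_{D\in\D}\beta_F^*(D)^2\,\ell(D)\,\nu(D)^{1-1/d}.
\end{equation}

Call $Q\in\Delta_k$ \emph{thin} if the points $z_R$, with $R\in\Delta_{k+m}$ and $R\subset Q$, all lie within $\rho_{k+m}$ of one affine $(d-1)$-plane. Otherwise call it \emph{thick}. Similar dichotomies are used in \cite{AT,ENV}.

If $Q$ is thick, choose $d+1$ of these points, $z_{R_0},\dots,z_{R_d}$, each at distance more than $\rho_{k+m}$ from the affine span of the previous ones. Let $W_Q$ be the $d$-plane through $z_Q$ parallel to their span. Every unit vector parallel to $W_Q$ is a combination of the $z_{R_i}-z_{R_0}$ with coefficients bounded by $C_m/\rho(Q)$. Therefore, for every $d$-plane $L$,
\begin{equation}\label{tilt}
\|\pi_{W_Q}-\pi_L\|\le C_m\,\rho(Q)^{-1}\max_i\dist(z_{R_i},L).
\end{equation}

\subsection{Stopping time regions and bi-Lipschitz surfaces}

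Fix a large integer $N$; no estimate will depend on it. For $T\in\Delta$ let $\Stop(T)$ be the family of maximal cubes $Q\subset T$ for which at least one of the following holds:
\begin{enumerate}
\item[(S1)] $\sum_{Q\subset P\subset T}b(P)^2\ge\delta$;
\item[(S2)] $Q$ is thin;
\item[(S3)] $Q$ is of generation at least $N$.
\end{enumerate}
This is a finite partition of $T$, possibly equal to $\{T\}$. Let $\Tree(T)$ be the family of cubes $P\subset T$ that contain a cube of $\Stop(T)$. The cubes of $\Tree(T)\setminus\Stop(T)$ are called \emph{interior}.

\begin{lemma}\label{flat}
If $\delta$ is small enough, depending on $m$, there are points $p_Q\in\R^d$, $Q\in\Stop(T)$, such that
\begin{equation}\label{bilip}
C^{-1}|x_Q-x_{Q'}|\le|p_Q-p_{Q'}|\le C|x_Q-x_{Q'}|.
\end{equation}
Moreover,
\begin{equation}\label{pack}
\sum_{Q\in\Stop(T),\,Q\subset P}w(Q)\le C\,w(P)\quad\text{for }P\in\Tree(T).
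\end{equation}
\end{lemma}

\begin{proof}
We may assume that $T$ is interior. Let $r_k=\frac9{10}10^{-k}\rho(T)$, and let $X_k$ consist of the points $z_P$, where $P$ is an interior cube $k$ generations below $T$. Interior cubes are thick, so we may attach the plane $W_P$ to $z_P$. Since $|z_P-x_P|\le\rho(P)/100$, the set $X_k$ is $r_k$-separated, and each point of $X_{k+1}$ is at distance less than $2r_k$ from $X_k$.

Fix $y\in\R^n$, and let $K$ be the largest index such that $X_K$ meets $B(y,10^4r_K)$. If there is none, all the $\varepsilon_k(y)$ vanish. Otherwise $\varepsilon_k(y)=0$ for $k>K+1$. Choose an interior cube $P_K$ that gives a point of this intersection, and let $P_K\subset P_{K-1}\subset\dots\subset P_0=T$ be its ancestors. Then $|x_{P_k}-y|\le10^4\rho(P_k)$.

For $1\le k\le K$, all the points that occur in $\varepsilon_k(y)$, and all the points used to define their planes, occur in the definition of $b(P_k)$. Comparing each plane with an optimal plane for $b(P_k)$ by means of \eqref{tilt}, we get $\varepsilon_k(y)\le C_mb(P_k)$. Only points of $X_K$ occur in $\varepsilon_{K+1}(y)$, so likewise $\varepsilon_{K+1}(y)\le C_mb(P_K)$. As (S1) fails for $P_K$,
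\[
\sum_k\varepsilon_k(y)^2\le C_m\delta .
\]
For small $\delta$, Theorem \ref{DTthm} thus provides a $C_0$-bi-Lipschitz map $g$.

Let $Q\in\Stop(T)$, and let $P$ be its parent. Then $P$ is interior and $b(P)<\sqrt\delta$. Both $z_P$ and $z_Q$ occur in $b(P)$, so \eqref{tilt} gives $\dist(z_Q,W_P)\le C_m\sqrt\delta\,\rho(Q)$. Hence $\dist(z_Q,g(\R^d))\le C_m\sqrt\delta\,\rho(Q)$. For small $\delta$ we can choose $p_Q$ with $|g(p_Q)-x_Q|\le\rho(Q)/50$, and \eqref{bilip} follows from \eqref{sep}.

By \eqref{sep} and \eqref{bilip}, the balls $B(p_Q,c\rho(Q))\subset\R^d$ are disjoint. Those with $Q\subset P$ lie in one ball of radius $C\rho(P)$. So $\sum_{Q\subset P}\rho(Q)^d\le C\rho(P)^d$, and \eqref{holder} gives \eqref{pack}.
\end{proof}

\subsection{A corona decomposition}

For $R\in\Delta_k$ let $\Delta^m(R)$ be the family of its descendants in $\Delta_{k+m}$, and put
\[
\Next(R)=\bigcup_{T\in\Delta^m(R)}\Stop(T).
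\]
We define the \emph{top cubes} inductively. The cube $F$ is a top cube. If $R$ is a top cube of generation less than $N$, so are all the cubes of $\Next(R)$. Top cubes of generation at least $N$ are called \emph{final}; they partition $F$. Let $\mathcal T$ be the finite family of the other top cubes.

\begin{proposition}\label{corona}
If $m$ is large enough, then $\sum_{R\in\mathcal T}w(R)\le C_m(1+\delta^{-1}\mathcal B)$.
\end{proposition}

\begin{proof}
By \eqref{pack} and \eqref{holder},
\[
\sum_{Q\in\Next(R)}w(Q)\le C\sum_{T\in\Delta^m(R)}w(T)\le C\,10^{-m}\big(\#\Delta^m(R)\big)^{1/d}\,w(R).
\]
This is always at most $C_mw(R)$. The points $z_T$, $T\in\Delta^m(R)$, are $\frac9{10}10^{-m}\rho(R)$-separated, so $\#\Delta^m(R)\le C10^{m(d-1)}$ when $R$ is thin. In that case the right-hand side is at most $C10^{-m/d}w(R)\le\frac12w(R)$, if $m$ is large.

Let $W_1$ be the total weight of the cubes of $\mathcal T\setminus\{F\}$ that satisfy (S1), and let $W_2$ be the total weight of the remaining cubes of $\mathcal T\setminus\{F\}$, which are thin. Each of the latter belongs to $\Next(R)$ for some $R\in\mathcal T$. Therefore
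\[
W_2\le C_m\big(w(F)+W_1\big)+\tfrac12W_2 ,
\]
and it remains to bound $W_1$.

For each $T$, exchanging sums and using \eqref{pack},
\[
\delta\sum_{\substack{Q\in\Stop(T)\\ \text{(S1) holds}}}w(Q)
\le\sum_{Q\in\Stop(T)}w(Q)\sum_{Q\subset P\subset T}b(P)^2
\le C\sum_{P\in\Tree(T)}b(P)^2w(P).
\]
The families $\Tree(T)$, for $T\in\Delta^m(R)$ and $R\in\mathcal T$, are disjoint. Hence $W_1\le C\delta^{-1}\mathcal B$.
\end{proof}

\subsection{Construction of the map}

From now on we ignore cubes of $\nu$-measure zero. We attach to each top cube $R$ an open convex set $\Omega_R\subset U$ with $|\Omega_R|=\nu(R)$, and we keep track of
\[
a(R)=\rho(R)\Per(\Omega_R).
\]
If $\Omega_R$ were a cube, $a(R)$ would be a fixed multiple of $w(R)$. Our sets may be very eccentric, but we shall see that the eccentricity does not build up.

Start with $\Omega_F=U$. Suppose that $\Omega_R$ is known for some $R\in\mathcal T$. First use Lemma \ref{slab} to partition it into convex sets $\Omega_T$, $T\in\Delta^m(R)$, with $|\Omega_T|=\nu(T)$. Then
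\begin{equation}\label{step1}
\rho(R)\sum_T\Per(\Omega_T)\le a(R)+C_mw(R).
\end{equation}
Next apply Lemma \ref{cells} to each $\Omega_T$, with the points $p_Q$ of Lemma \ref{flat} and the volumes $\nu(Q)$. This defines $\Omega_Q$ for $Q\in\Stop(T)$. By \eqref{bilip},
\begin{equation}\label{step2}
\sum_{Q\ne Q'\in\Stop(T)}|x_Q-x_{Q'}|\,S_{QQ'}\le C\rho(T)\Per(\Omega_T).
\end{equation}

The boundary of $\Omega_Q$ consists of the faces it shares with other cells and a part of $\partial\Omega_T$. So \eqref{sep} and \eqref{step2} give
\[
\sum_{Q\in\Stop(T)}\rho(Q)\Per(\Omega_Q)\le C\rho(T)\Per(\Omega_T).
\]
Now $\rho(T)=10^{-m}\rho(R)$, and $C$ does not depend on $m$. We fix $m$ so large that Proposition \ref{corona} holds and $C10^{-m}\le\frac12$ for this last constant, and then we fix $\delta$. By \eqref{step1},
\[
\sum_{Q\in\Next(R)}a(Q)\le\tfrac12a(R)+C_mw(R).
\]
Summing over $R\in\mathcal T$ and absorbing the first term on the right, we obtain
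\begin{equation}\label{asum}
\sum_{R\in\mathcal T}a(R)\le2a(F)+C_m\sum_{R\in\mathcal T}w(R).
\end{equation}

Define $u_N=x_Q$ on $\Omega_Q$ for each final cube $Q$. Almost everywhere in $U$,
\[
u_N=x_F+\sum_{R\in\mathcal T}v_R,\qquad
v_R=\sum_{Q\in\Next(R)}(x_Q-x_R)\mathbf 1_{\Omega_Q}.
\]
The jumps of $v_R$ inside the sets $\Omega_T$ are controlled by \eqref{step2}, and its jumps across their boundaries have size at most $C\rho(R)$. With \eqref{step1}, this gives $|Dv_R|(U)\le Ca(R)+C_mw(R)$. By \eqref{asum} and Proposition \ref{corona},
\[
|Du_N|(U)\le C_m(1+\delta^{-1}\mathcal B).
\]
The map $u_N$ pushes Lebesgue measure forward to $\sum_{Q\text{ final}}\nu(Q)\delta_{x_Q}$, which converges weakly to $\nu$ as $N\to\infty$. So \eqref{up} follows from \eqref{lsc} and \eqref{B}. \qed

\section{Proof of the lower bound - Theorem \ref{main}}\label{lower}

We begin with an estimate for a single curve. Let $\Gamma\subset\R^n$ be a continuum, and write $D^*=20\sqrt n\,\overline D$. For $D\in\D$ meeting $\Gamma$, let $h(D)$ be the least $h$ such that $\Gamma\cap D^*$ lies within distance $h$ of a line. The theorem of Jones \cite{Jo} and Okikiolu \cite{Ok} gives
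\begin{equation}\label{TST}
\sum_{D\cap\Gamma\neq\emptyset}\frac{h(D)^2}{\ell(D)}\le C\,\H^1(\Gamma).
\end{equation}

\begin{lemma}\label{curve}
If $\Gamma$ is a continuum and $F$ is closed, then
\[
\sum_{D\in\D,\ D\cap\Gamma\cap F\ne\emptyset}\lambda_F(D)^2\,\ell(D)\le C+C\,\H^1(\Gamma).
\]
\end{lemma}

\begin{proof}
In each generation, at most $C$ cubes with $16\sqrt n\,\ell(D)\ge\diam\Gamma$ meet $\Gamma$. Together they contribute at most $C$. For any other cube in the sum, put $\eta(D)=\max_{\Gamma\cap D^*}\dist(\cdot,F)$. We claim that
\begin{equation}\label{claim}
\lambda_F(D)\le\frac{h(D)+\eta(D)}{\ell(D)}.
\end{equation}

Let $x$ and $r$ be as in the definition of $\lambda_F(D)$. Since $\lambda_F\le1$, we may assume $h(D)\le r/2$. Pick $x_0\in D\cap\Gamma$. The ball $\overline B(x_0,2r)$ lies in $D^*$ and does not contain $\Gamma$. So the component of $\Gamma\cap\overline B(x_0,2r)$ that contains $x_0$ reaches the boundary of the ball. Its projection onto an optimal line contains a segment $I$ of length $r$ that starts at the projection of $x_0$. Then $I\subset\overline B(x,2r)$, and every point of $I$ is within $h(D)+\eta(D)$ of $F$. This proves \eqref{claim}.

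In view of \eqref{TST}, it remains to sum $\eta(D)^2/\ell(D)$. Let $\varphi=\dist(\cdot,F)$, and take $y\in\Gamma\cap D^*$ with $\varphi(y)=\eta=\eta(D)>0$. Since $\Gamma$ is connected and meets $F$, its length in $B(y,\eta/2)$ is at least $\eta/2$. Thus
\[
\eta^2\le4\int_{\Gamma\cap B(y,\eta/2)}\varphi\,d\H^1 .
\]
As $D$ meets $F$, both $\varphi$ and $\dist(\cdot,D)$ are at most $C\ell(D)$ on this ball. Therefore
\[
\sum_D\frac{\eta(D)^2}{\ell(D)}
\le C\int_{\Gamma\cap\{\varphi>0\}}\varphi\sum_{k\,;\ 2^{-k}\ge\varphi/C}2^k\,d\H^1
\le C\,\H^1(\Gamma).\qedhere
\]
\end{proof}

Now let $u\in BV(U;\R^n)$ push Lebesgue measure forward to $\nu$. Fix $i\le d$, and label the lines parallel to the $i$th axis by $y'\in(0,1)^{d-1}$. For almost every $y'$, the restriction of $u$ to the line takes almost all of its values in $F$ and has finite essential variation $V_i(y')$. Moreover $\int V_i\le|Du|(U)$; see \cite[Section 3.11]{AFP}. Filling the jumps with segments, we find a continuum $\Gamma_i(y')$ of length at most $V_i(y')$ that contains the essential range of the restriction.

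Let $A_i(D)$ be the set of $y'$ whose line meets $u^{-1}(D)$ in positive length. For almost every $y'\in A_i(D)$, the set $D\cap\Gamma_i(y')\cap F$ is not empty. After a null set is removed from $u^{-1}(D)$, its $i$th coordinate projection lies in $A_i(D)$ for each $i$. The Loomis--Whitney inequality \cite{LW} gives $\nu(D)^{d-1}\le\prod_i|A_i(D)|$, and hence
\[
\nu(D)^{1-1/d}\le\sum_{i=1}^d|A_i(D)|.
\]
By Lemma \ref{curve},
\[
\sum_D\lambda_F(D)^2\,\ell(D)\,\nu(D)^{1-1/d}
\le\sum_{i=1}^d\int\big(C+CV_i(y')\big)\,dy'\le C+C|Du|(U).
\]
This is \eqref{low}, and Theorem \ref{main} is proved. \qed

\section{Proof of the pointwise results - Theorems \ref{suff} and \ref{nec}}\label{pointwise}

In this section the constants may depend on the measure and on the sets that we choose. To prove that $\mu$ is $d$-rectifiable on a Borel set $G$, it suffices by exhaustion to do the following. In each Borel subset of $G$ of positive measure, we find a compact set $F$ of positive measure such that $\nu=\mu|_F/\mu(F)$ has $\V(\nu)<\infty$. Proposition \ref{BV} then shows that $\nu$ is $d$-rectifiable. After an integer translation, we may assume that the subset lies in $[0,1)^n$.

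\begin{proof}[Proof of Theorem \ref{suff}]
In the given subset, choose a set $E$ of positive measure on which $J_\beta$ is bounded and the doubling inequality holds with a uniform constant below a uniform radius. By the density theorem for Radon measures and Egorov's theorem, there is a compact $F\subset E$ of positive measure such that
\[
\mu(E\cap B(y,r))\ge\tfrac12\mu(B(y,r))\quad\text{for all $y\in F$ and all small $r$.}
\]

Let $D\in\D$ have a small side $\ell$ and contain a point $y_D\in F$. Put $A=3M\sqrt n$, and take $x\in E\cap B(y_D,\ell)$ and $A\ell\le r\le2A\ell$. The ball $B(x,r)$ contains each ball $B(y,s)$ in the definition of $\beta_F^*(D)$, and $\mu(B(x,r))\le C\mu(B(y,s))$ by doubling at $y$. So $\beta^*_F(D)\le C\beta(x,r)$. Also
\[
\nu(D)^{1-1/d}\le C\mu(B(x,r))^{1-1/d}\le C\,\frac{\mu(E\cap B(y_D,\ell))}{\mu(B(x,r))^{1/d}}.
\]
Averaging over $x$ and $r$, we get
\[
\beta_F^*(D)^2\,\ell\,\nu(D)^{1-1/d}
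\le C\int_{E\cap B(y_D,\ell)}\int_{A\ell}^{2A\ell}
\frac{\beta(x,r)^2}{\theta(x,r)^{1/d}}\,\frac{dr}r\,d\mu(x).
\]
The regions of integration have bounded overlap, so the sum over the small cubes is at most $C\int_EJ_\beta\,d\mu<\infty$. Only finitely many other cubes meet $F$. By \eqref{up}, $\V(\nu)<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{radon}]
Choose $E\subset\Sigma$ of positive measure on which the sum in the statement is bounded. By martingale convergence and Egorov's theorem, there is a compact $F\subset E$ of positive measure such that $\mu(E\cap D)\ge\frac12\mu(D)$ for all small $D$ that meet $F$. For those of positive measure,
\[
\beta^*_F(D)\le\beta^*_\Sigma(D)\quad\text{and}\quad
\nu(D)^{1-1/d}\le C\mu(E\cap D)\,\mu(D)^{-1/d}.
\]
So the sum in \eqref{up} converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
Let $F$ be the intersection of $E$, a Lipschitz image of $[0,1]^d$, and a closed unit cube, which we may take to be $[0,1]^n$. Suppose $\mu(F)>0$, and let $\nu=\mu|_F/\mu(F)$. By Proposition \ref{BV}, $\V(\nu)<\infty$.

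If $x\in D\cap F$ and $2\sqrt n\,\ell(D)\le r\le4\sqrt n\,\ell(D)$, then $\lambda_E(x,r)\le\lambda_F(D)$ and $\mu(B(x,r))\ge\mu(F)\nu(D)$. By \eqref{low},
\[
\int_F\int_0^1\frac{\lambda_E(x,r)^2}{\theta(x,r)^{1/d}}\,\frac{dr}r\,d\nu(x)
\le C\sum_D\lambda_F(D)^2\,\ell(D)\,\nu(D)^{1-1/d}<\infty .
\]
So the set in the statement meets $F$ in a null set.
\end{proof}

Corollary \ref{char} follows from the two theorems, with $E=\Sigma$.

\section{Some examples - Theorem \ref{ex}}\label{examples}

We place a family of doubling measures $\mu_p$, $p\ge d/2$, on a product of snowflakes. The snowflakes make the density decrease, and the measure compensates by concentrating. The idea of balancing these two effects appears in examples of Preiss \cite{Pr}. In this section the constants depend only on $d$.

\subsection{The support}

Let $\varphi_j=\varphi\,j^{-1/4}$ for $j\ge1$, where $\varphi>0$ is small. Start with $\gamma_0(t)=(t,0)$ on $[0,1]$. To obtain $\gamma_j$ from $\gamma_{j-1}$, replace each segment by four segments of equal length, with the same endpoints overall, that make the angles $0,\varphi_j,-\varphi_j,0$ with it. The map $\gamma_j$ is affine on the $4$-adic intervals of generation $j$. Its segments have length $\ell_j$, where
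\[
\ell_0=1,\qquad\ell_j=\frac{\ell_{j-1}}{2+2\cos\varphi_j}.
\]
At a vertex created at step $i$, the polygon turns by at most $2\varphi_i$, and this angle does not change later.

The limit $\gamma$ satisfies $|\gamma-\gamma_j|\le C\varphi_j\ell_j$. If $4^{-j}\le|s-t|\le4^{1-j}$, then $\gamma_j$ turns by at most $10\varphi$ between $s$ and $t$. For small $\varphi$ it follows that
\begin{equation}\label{koch}
\ell_j/2\le|\gamma(s)-\gamma(t)|\le5\ell_j .
\end{equation}
In particular $\gamma$ is injective, and $\diam\gamma([s,t])\le C|\gamma(s)-\gamma(t)|$. Put
\[
\Phi(t_1,\dots,t_d)=(\gamma(t_1),\dots,\gamma(t_d)),\qquad\Sigma=\Phi([0,1]^d)\subset\R^{2d}.
\]

\begin{lemma}\label{lam}
If $x\in\Sigma$ and $\ell_{j+1}\le r\le\ell_j$ with $j\geq1$, then $\lambda_\Sigma(x,r)\ge c\varphi_j$.
\end{lemma}

\begin{proof}
Suppose that a segment of length $r$ lies within $h>0$ of $\Sigma$. We may assume $h\le r/(4\sqrt d)$. Its projection on one of the $d$ planar factors is a segment $I$ of length at least $r/\sqrt d$ that lies within $h$ of $\gamma([0,1])$.

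Divide $I$ into pieces of length at most $h$, and choose a point $\gamma(t_i)$ within $h$ of each division point, endpoints included. The arc between $\gamma(t_i)$ and $\gamma(t_{i+1})$ has diameter at most $Ch$. The union of these arcs is an arc of diameter at least $r/(2\sqrt d)$ that stays within $Ch$ of $I$.

By \eqref{koch}, its parameter interval contains a $4$-adic interval of a generation $k-1$ with $j\le k\le j+C$. The endpoints and the midpoint of that interval are mapped to a triangle whose smallest height is $\ell_k\sin\varphi_k$. Hence $h\ge c\varphi_jr$.
\end{proof}

\subsection{The measures}

We define a probability measure $\sigma$ on $[0,1]^d$ by dividing the mass of each $4$-adic cube among its $4^d$ children. Call a child \emph{inner} if it does not touch the boundary of its parent; there are $2^d$ of these. Let $a_j=A\varphi_j$, where $A=A(d)$ is large, and take $\varphi$ so small that $a_j\le\frac12$. For a cube $Q$ of generation $j-1$, the rule is as follows.
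\begin{itemize}
\item If $\sigma(Q)>j^p\,\ell_{j-1}^d$, all children get the fraction $4^{-d}$ of the mass.
\item Otherwise, half of the inner children get the fraction $4^{-d}(1+a_j)$, the other half get $4^{-d}(1-a_j)$, and the remaining children get $4^{-d}$.
\end{itemize}

Fixing the weights of the outer children is a usual way to ensure doubling; compare \cite{GKS,BS3}. Indeed, suppose that two cubes of the same generation touch, and that their ancestors first differ in generation $i$. No later ancestor of either is an inner child, so
\begin{equation}\label{adj}
\text{the ratio of their masses is at most }\frac{1+a_i}{1-a_i}.
\end{equation}
Thus $\sigma$ is doubling on $[0,1]^d$. By \eqref{koch}, its image $\mu=\mu_p$ under $\Phi$ is doubling, with support $\Sigma$.

Let $Q_j(t)$ be the cube of generation $j$ that contains $t$, and put $\theta_j(t)=\sigma(Q_j(t))/\ell_j^d$. Then $\theta(\Phi(t),r)$ is comparable to $\theta_j(t)$ when $\ell_{j+1}\le r\le\ell_j$. We have
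\[
\theta_j=\theta_{j-1}(1+\xi_j)e^{-g_j},\qquad
\xi_j\in\{0,\pm a_j\},\qquad g_j=d\log\frac2{1+\cos\varphi_j},
\]
and $d\varphi_j^2/4\le g_j\le d\varphi_j^2/2$. The density can increase at step $j$ only if $\theta_{j-1}\le j^p$. By induction,
\begin{equation}\label{thup}
\theta_j\le2j^p\quad\text{for }j\geq1.
\end{equation}

\begin{lemma}\label{mart}
Let $1/d\le q\le3/4$ and $pq>1/2$. Then, $\sigma$-almost everywhere, $\sum_j\varphi_j^2\theta_j^{-q}<\infty$ and $\theta_j\to\infty$.
\end{lemma}

\begin{proof}
Put $Z_j=\theta_j^{-q}$, and let $\mathbb E_{j-1}$ be the $\sigma$-average over the cube of generation $j-1$. Note that $q(1-q)\ge1/(4d)$. If $\theta_{j-1}\le j^p$, then
\begin{align*}
\frac{\mathbb E_{j-1}Z_j}{Z_{j-1}}
&=e^{qg_j}\Big(1-2^{-d}+2^{-d-1}\big[(1+a_j)^{1-q}+(1-a_j)^{1-q}\big]\Big)\\
&\le e^{g_j}\big(1-2^{-d-1}q(1-q)a_j^2\big)\le1-g_j,
\end{align*}
provided $A$ is large. Otherwise $Z_{j-1}\le j^{-pq}$ and $Z_j\le(1+2g_j)Z_{j-1}$. In both cases
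\[
\mathbb E_{j-1}Z_j\le(1-g_j)Z_{j-1}+3g_jj^{-pq},
\]
and the last terms are summable because $pq>1/2$.

Integrating and summing gives $\sum_jg_j\int Z_{j-1}\,d\sigma<\infty$, which proves the first claim. Also, $Z_j+3\sum_{i>j}g_ii^{-pq}$ is a nonnegative supermartingale, so $Z_j$ converges almost everywhere. Since $\sum g_j=\infty$, the limit is $0$.
\end{proof}

\begin{lemma}\label{tang}
For $\mu$-almost every $x$, we have $\beta(x,r)\le C\varphi_j$ when $\ell_{j+1}\le r\le\ell_j$ and $j$ is large. Moreover, every tangent measure at $x$ is a multiple of $\H^d$ on a $d$-plane.
\end{lemma}

\begin{proof}
At each step, the conditional probability of entering an inner child is $2^{-d}$. By the Borel--Cantelli lemma, for almost every $t$ and all large $j$ there is an $i\in[j/2,3j/4]$ such that $Q_i(t)$ is an inner child. Then $B(t,4^{-3j/4})$ lies in the interior of $Q_{i-1}(t)$. So the vertices of $\gamma_j$ that are relevant in this ball were created at step $i$ or later, and have angles at most $C\varphi_j$. By \eqref{adj}, touching cubes of equal size in the ball have mass ratio at most $1+C\varphi_j$.

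Fix an integer $K$. For large $j$, on $B(t,K4^{-j})$ the map $\Phi$ is within $C_K\varphi_j\ell_j$ of an affine similarity $\R^d\to\R^{2d}$ of ratio $4^j\ell_j$. The cubes of generation $j+K$ in this ball have equal masses up to a factor $1+C_K\varphi_j$. Together with \eqref{koch}, the first fact gives the bound on $\beta$. Letting $j\to\infty$ and then $K\to\infty$, the two facts identify the tangent measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Take $p=d/2$. Lemmas \ref{mart} and \ref{tang} give the first two properties, and the third for $1/d<q\le3/4$. Since $\theta(x,r)\to\infty$, a sequence of exponents decreasing to $1/d$ gives the third property for all $q>1/d$ at once. On the other hand, Lemma \ref{lam} and \eqref{thup} show that
\[
\int_0^1\frac{\lambda_\Sigma(x,r)^2}{\theta(x,r)^{1/d}}\,\frac{dr}r
\ge c\sum_j\varphi_j^2\,j^{-1/2}=c\,\varphi^2\sum_j\frac1j=\infty .
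\]
By Theorem \ref{nec}, $\mu$ is purely $d$-unrectifiable.
\end{proof}

\begin{remark}
All the $\mu_p$ satisfy the hypotheses of Corollary \ref{char}. If $p>d/2$, Lemma \ref{mart} applies with $q=1/d$, and so $J_\beta<\infty$ almost everywhere. Thus $\mu_p$ is $d$-rectifiable exactly when $p>d/2$. For $d/2<p\le d$ the density is infinite, and $\int_0^1\theta^{-1/d}\,dr/r=\infty$ by \eqref{thup}. In this range the convergence of $J_\beta$ depends on the flatness of $\Sigma$ as well as on the growth of the density.
\end{remark}

\end{document}
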